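\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amssymb,dsfont}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\NN}{\mathbb N}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\ind}[1]{\mathds 1_{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\Id}{\mathrm I}

\title[Dimension-free estimates for $1$-symmetric bodies]{On discrete Hardy--Littlewood maximal functions over $1$-symmetric convex bodies in $\ZZ^d$: dimension-free estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

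\begin{document}

\begin{abstract}
We prove that the discrete Hardy--Littlewood maximal function, with the supremum taken over all convex bodies invariant under permutations and sign changes of the coordinates, is bounded on $\ell^p(\ZZ^d)$ for every $p\in(1,\infty]$ with a constant depending only on $p$. Neither symmetry can be omitted. We also obtain dimension-free bounds for the discrete spherical maximal function in the whole range $d\ge5$, $p>d/(d-2)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations and statement of the results}
Let $G\subset\RR^d$ be a symmetric convex body, that is, a compact convex set with non-empty interior and $G=-G$. The continuous and the discrete averages over $G$ are
\[
M^Gf(x)=\frac1{|G|}\int_Gf(x-y)\,{\rm d}y,\qquad
\cM^Gf(x)=\frac1{|G\cap\ZZ^d|}\sum_{y\in G\cap\ZZ^d}f(x-y).
\]
Let $C_p(d,G)$ be the norm of $\sup_{t>0}|M^{tG}f|$ on $L^p(\RR^d)$, and let $\mathcal C_p(d,G)$ be the norm of $\sup_{t>0}|\cM^{tG}f|$ on $\ell^p(\ZZ^d)$. The basic examples are the unit balls $B^q$ of the $\ell^q$ norms, $q\in[1,\infty]$.

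Stein \cite{St2} bounded $C_p(d,B^2)$ independently of $d$ for all $p>1$. Bourgain \cite{B1,B2} and Carbery \cite{Car} bounded $C_p(d,G)$ independently of $d$ and $G$ for $p>3/2$. The range $p>1$ was reached for $B^q$ by M\"uller \cite{Mul} when $q<\infty$, with constants depending on $q$, and by Bourgain \cite{B3} when $q=\infty$.

The discrete theory was started by Bourgain, Mirek, Stein and Wr\'obel. In \cite{BMSW1} they treated cubes for $p>3/2$, and found ellipsoids for which $\mathcal C_p(d,G)\gtrsim_p(\log d)^{1/p}$. In \cite{BMSW2} they raised the problem for the balls $B^q$, and proved a dimension-free bound for $B^2$, dyadic radii and $p\ge2$. Further partial results were obtained in \cite{KMPW,NW,KNW}. Recently Jin and Su \cite{JS}, and Hormozi, Niksi\'nski and Wr\'obel \cite{HNW}, bounded $\mathcal C_p(d,B^2)$ for all $p>1$, which answered a question of Stein. Mirek, Szarek and Wr\'obel \cite{MSzW} did the same for $\mathcal C_p(d,B^\infty)$. To our knowledge no such bound was available for any other $q$, even for $p=2$.

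A convex body is \emph{$1$-symmetric} if it is invariant under all permutations and sign changes of the coordinates. Let $\cF_d$ be the family of these bodies in $\RR^d$. For $G\in\cF_d$ and $p\ge2$, Niksi\'nski \cite{Nik} obtained dimension-free bounds for dyadic dilations and for small dilations. He conjectured that $\mathcal C_p(d,G)$ is bounded uniformly in $d$, $G\in\cF_d$ and $p\ge2$, see \cite[Conjecture 1.7]{Nik}. Our main result proves this conjecture, extends it to all $p>1$, and moves the supremum over $G$ inside the norm.

\begin{theorem}\label{thm:main}
For every $p\in(1,\infty]$ there is $C_p>0$ such that for all $d\in\NN$ and $f\in\ell^p(\ZZ^d)$,
\[
\big\|\sup_{G\in\cF_d}|\cM^Gf|\big\|_{\ell^p(\ZZ^d)}\le C_p\|f\|_{\ell^p(\ZZ^d)}.
\]
In particular, $\mathcal C_p(d,B^q)\le C_p$ for all $d\in\NN$ and $q\in[1,\infty]$.
\end{theorem}

The continuous analogue follows by a limiting argument. For $p\le3/2$ it appears to be new even for the dilates of one general $1$-symmetric body.

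\begin{corollary}\label{cor:cont}
For all $p\in(1,\infty]$ and $d\in\NN$ we have $\|\sup_{G\in\cF_d}|M^Gf|\|_{L^p(\RR^d)}\le C_p\|f\|_{L^p(\RR^d)}$.
\end{corollary}

For $d\ge5$ and an integer $n\ge0$, let $\mathcal S_n^df(x)$ be the average of $f(x-y)$ over the points $y\in\ZZ^d$ with $|y|^2=n$. Magyar, Stein and Wainger \cite{MSW} showed that $\sup_n|\mathcal S_n^df|$ is bounded on $\ell^p(\ZZ^d)$ exactly when $p>d/(d-2)$. A dimension-free bound for $p\ge2$ was proved in \cite{HNW}, where the case $p<2$ was left open. We obtain the whole range by a short reduction to Euclidean balls.

\begin{theorem}\label{thm:sphere}
For every $p\in(1,\infty]$ there is $C_p>0$ such that, for all $d\ge5$ with $p>d/(d-2)$ and all $f\in\ell^p(\ZZ^d)$,
\[
\big\|\sup_{n\ge0}|\mathcal S^d_nf|\big\|_{\ell^p(\ZZ^d)}\le C_p\|f\|_{\ell^p(\ZZ^d)}.
\]
\end{theorem}

The hypotheses of Theorem \ref{thm:main} cannot be dropped. At $p=1$ the weak type constants are unbounded already for cubes, by \cite{Ald} and \cite[Theorem 1]{KMPW}. The ellipsoids from \cite{BMSW1} are invariant under sign changes, so permutations are needed. The next result shows that sign changes are needed as well, which answers \cite[Question 1.9]{Nik}.

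\begin{proposition}\label{prop:ex}
For every $d\ge6$ there is a permutation invariant symmetric convex body $G\subset\RR^d$ such that $\mathcal C_p(d,G)\ge\frac14\lfloor d/6\rfloor^{1/p}$ for all $p\in(1,\infty)$.
\end{proposition}

We do not settle the continuous problem for arbitrary bodies and $p\le 3/2$, nor the weak type $(1,1)$ problem for Euclidean balls.

To prove Theorem \ref{thm:main} we sort the sets $G\cap\ZZ^d$ into dyadic scales according to their $\ell^1$ radius, the parameter used in \cite{Nik}. The argument then has two steps.

\subsection{The single-scale case}
Section \ref{sec:2} bounds the supremum over all bodies of one scale. It uses three tools.
\begin{enumerate}
\item[(i)] Proposition \ref{prop:part}, based on the method of types \cite{CK}, cuts $\ZZ^d$ into boundedly many pieces which do not depend on the body. On each piece all the averaging kernels are dominated by one product measure $\mu^{\otimes d}$, up to a small exponential factor.
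\item[(ii)] We expand each piece in the Hoeffding decomposition \cite{Hoe} relative to $\mu^{\otimes d}$. The term of order $k$ is a superposition of operators which do not depend on the body, and Lemma \ref{lem:h} shows that its coefficients are exponentially small in $k$.
\item[(iii)] Lemma \ref{lem:T} bounds these operators on $\ell^p$. The idea of mixing $\mu$ with a two-point measure and interpolating in the mixing parameter is due to Mirek, Szarek and Wr\'obel \cite{MSzW}, who bounded the first derivative in the case of cubes. We need all derivatives, with exponential control in their order.
\end{enumerate}
The terms of high order are exponentially small on $\ell^2$. As in \cite{BMSW2,HNW}, the frequency $(1/2,\ldots,1/2)$ has to be treated on an equal footing with the origin.

\subsection{The multi-scale case}
In Section \ref{sec:3} the same expansion is used to compare the averages with a diffusion semigroup on $\ell^2$. The scales are then combined by the bootstrap argument of Nagel, Stein and Wainger \cite{NSW} and Carbery \cite{Car}. The remaining three results are proved in Section \ref{sec:4}.

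\subsection{Notation}
\begin{enumerate}
\item[1.] The letters $C,c$ denote positive absolute constants which may change from line to line. We write $X\lesssim Y$ for $X\le CY$, and $X\simeq Y$ for a two-sided bound. Subscripts indicate dependence on parameters. No constant depends on the dimension, the scale or the body.
\item[2.] We set $\NN_d=\{1,\ldots,d\}$, $\DD=\{1,2,4,\ldots\}$ and $\ZZ_*=\ZZ\setminus\{0\}$. The $\ell^1$ and Euclidean norms of a vector are $|x|_1$ and $|x|$. We abbreviate $\|\cdot\|_{\ell^p(\ZZ^d)}$ to $\|\cdot\|_p$, and $p'$ is the exponent dual to $p$.
\item[3.] We put $e(t)=e^{2\pi it}$, $\|t\|=\operatorname{dist}(t,\ZZ)$ and $\hat f(\xi)=\sum_xf(x)e(x\cdot\xi)$ for $\xi\in\TT^d\equiv[-1/2,1/2)^d$. Also $|\xi|_\infty=\max_i\|\xi_i\|$.
\item[4.] A kernel $\Phi\in\ell^1(\ZZ^d)$ is identified with a measure and with a convolution operator, and $\Id$ is the unit mass at $0$. The marginal of $\Phi$ in the first $k$ variables is $\Phi^{(k)}$. \emph{Invariant} means invariant under permutations and sign changes.
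\item[5.] Let $\chi(x)=(-1)^{x_1+\cdots+x_d}$ and $\xi^*=\xi+(1/2,\ldots,1/2)$. Then $\widehat{\chi\Phi}(\xi)=\hat\Phi(\xi^*)$ and $(\chi\Phi)*f=\chi\cdot(\Phi*(\chi f))$. Let $\Omega$ be the set of $\xi\in\TT^d$ such that $\|\xi_i\|\le1/4$ for at least $d/2$ indices $i$. Then $\Omega\cup\Omega^*=\TT^d$.
\end{enumerate}

\section{Estimates for the maximal function: a single scale}\label{sec:2}

For $N\in\DD$ let $\cA_N$ be the finite family of sets $A=G\cap\ZZ^d$, $G\in\cF_d$, with $N\le\max_{x\in A}|x|_1<2N$. Put $K_A=\ind A/|A|$. In this section $N$ is fixed, and $\max_A$ always runs over $\cA_N$.

\begin{theorem}\label{thm:single}
For every $p\in(1,2]$ we have $\|\max_A|K_A*f|\|_p\lesssim_p\|f\|_p$.
\end{theorem}

All estimates will be expressed through the parameters
\[
D=\min\{N,d\},\qquad\rho=D/d,\qquad L=\max\{1,\lfloor N/d\rfloor\}.
\]
A typical point of $A$ has about $D$ non-zero coordinates, of size about $L$. Note that $L=1$ or $\rho=1$, and that every $A\in\cA_N$ lies in $\mathcal X=\{x\in\ZZ^d:|x|_1<4LD\}$. Define
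\begin{gather*}
W(s)=1+\frac{s^2}{L^2},\qquad w(0)=\frac1L,\qquad w(s)=\frac{\rho}{LW(s)^3}\quad(s\in\ZZ_*),\\
\psi_0(\theta)=\rho\min\{1,L^2\|\theta\|^2\},\qquad\psi(\xi)=\sum_{i=1}^d\psi_0(\xi_i)\le D.
\end{gather*}
Then
\begin{equation}\label{eq:w}
\sum_{s\in\ZZ_*}w(s)W(s)^2\lesssim\rho,\qquad1-\cos(2\pi s\theta)\lesssim\rho^{-1}W(s)\psi_0(\theta).
\end{equation}
An even probability measure $\mu$ on $\ZZ$ is called \emph{regular} if
\begin{equation}\label{eq:reg}
\mu\le C_1w\qquad\text{and}\qquad1-|\hat\mu|\ge c_1\psi_0,
\end{equation}
where $C_1>1>c_1>0$ are absolute constants fixed in the proof of the next proposition. By \eqref{eq:w}, a regular measure also satisfies $1-\hat\mu\lesssim\psi_0$.

\begin{proposition}\label{prop:part}
For every $\eps\in(0,1)$ there are $M,a>0$, depending only on $\eps$, with the following property. The set $\mathcal X$ can be partitioned into at most $M$ invariant sets $B$, each equipped with an even and strictly positive probability measure $\mu_B$ on $\ZZ$, so that for all $A\in\cA_N$:
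\begin{enumerate}
\item[1.] $K_A\ind B\le Me^{\eps D}\mu_B^{\otimes d}$.
\item[2.] Every line parallel to a coordinate axis meets $B$ in at most $M$ intervals of integers, and $\sum_s|\mu_B(s+1)-\mu_B(s)|\le M/L$.
\item[3.] The sets $B$ for which $\mu_B$ is not regular have total $K_A$-measure at most $Me^{-aD}$.
\end{enumerate}
\end{proposition}

In particular the invariant function $K^\sharp=\max_AK_A$ satisfies
\begin{equation}\label{eq:env}
\|K^\sharp\|_1\lesssim_\eps e^{\eps D}\qquad\text{for every }\eps>0.
\end{equation}

We need a notation for maximal estimates on $\ell^2$. Given kernels $(\Phi_A)_{A\in\cA_N}$, a set $\Theta\subseteq\TT^d$ and a function $\omega\ge0$, we write \emph{$\Phi_A\prec\omega$ on $\Theta$} if
\[
\big\|\max_A|\Phi_A*f|\big\|_2\lesssim\|\omega\hat f\|_{L^2(\TT^d)}\qquad\text{whenever $\hat f$ vanishes off $\Theta$}.
\]
We omit $\Theta$ if $\Theta=\TT^d$. In this section the implied constant may depend on the parameters $r$ and $\delta$ introduced below. Splitting $\hat f$ into two parts shows that $\Phi_A\prec\omega_1$ and $\Phi_A\prec\omega_2$ imply $\Phi_A\prec\min\{\omega_1,\omega_2\}$. Also, $\Phi_A\prec\omega(\xi)$ on $\Theta$ if and only if $\chi\Phi_A\prec\omega(\xi^*)$ on $\Theta^*$.

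Our source of such bounds is the following. Suppose that $\hat\Phi_A(\xi)=\sum_y\alpha_A(y)\beta(y,\xi)$ on $\Theta$, where $|\alpha_A|\le V$ and $\sum_y|\alpha_A(y)|\le m$ for all $A$. Then
\begin{equation}\label{eq:CS}
\Phi_A\prec\Big(m\sum_yV(y)|\beta(y,\xi)|^2\Big)^{1/2}\quad\text{on }\Theta.
\end{equation}
Indeed, if $\hat f_y=\beta(y,\cdot)\hat f$, then $|\Phi_A*f|^2\le m\sum_yV(y)|f_y|^2$, and we apply Plancherel's theorem.

\begin{proposition}\label{prop:dec}
For every $r\in(1,2)$ there are $a,D_0>0$, depending only on $r$, such that for $D\ge D_0$ one can write $K_A=\Gamma_A+R_A$, where $R_A\prec e^{-aD}$ and
\[
\big\|\max_A|\Gamma_A*f|\big\|_q\lesssim_r\|f\|_q\qquad\text{for }q\in[r,2].
\]
\end{proposition}

We first deduce the theorem from these two propositions.

\begin{proof}[Proof of Theorem \ref{thm:single}]
Take $r=(1+p)/2$. If $D<D_0$, then \eqref{eq:env} suffices. Otherwise the operator $f\mapsto\max_A|R_A*f|$ has norm $O_r(e^{-aD})$ on $\ell^2$. Since $R_A=K_A-\Gamma_A$, by \eqref{eq:env} it has norm $O_{r,\eps}(e^{\eps D})$ on $\ell^r$ for every $\eps>0$. We linearize the maximum, interpolate, and take $\eps$ small in terms of $p$. This bounds the operator on $\ell^p$, and the theorem follows.
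\end{proof}

\subsection{Some preparatory estimates}
Let $A=G\cap\ZZ^d\in\cA_N$. Convexity and invariance give three facts.
\begin{enumerate}
\item[(G1)] If $x\in G$ and $|y_i|\le|x_i|$ for all $i$, then $y\in G$.
\item[(G2)] If $x\in G$ and $0\le v\le|x_i|-|x_j|$, then we may decrease $|x_i|$ by $v$ and increase $|x_j|$ by $v$ without leaving $G$.
\item[(G3)] $G$ contains every point of $[-L,L]^d$ with at most $D$ non-zero coordinates.
\end{enumerate}
For (G3), use (G1) to find $x\in A$ with non-negative coordinates and $|x|_1=LD$, and average it over the permutations of a set of $D$ indices containing its support. From (G3) and $L^D=L^d$ we get
\begin{equation}\label{eq:size}
|A|\ge(2L)^D\binom dD\ge L^d(2/\rho)^D.
\end{equation}

The next two lemmas are proved by double counting. Versions of \eqref{eq:lines} and of \eqref{eq:many} appear in \cite[Section 3]{Nik}, and the latter goes back to \cite{BMSW2}.

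\begin{lemma}\label{lem:marg}
There is an absolute constant $C_0$ such that $K_A^{(k)}\le(C_0w)^{\otimes k}$ for $1\le k\le d/2$. Moreover,
\begin{equation}\label{eq:lines}
|\{x\in A:x_1=0\}|\le21|A|/L.
\end{equation}
\end{lemma}

\begin{proof}
Let $A_j=\{y\in\ZZ^j:(0,y)\in A\}$. We claim that
\begin{equation}\label{eq:sections}
|A_{j-1}|\le21|A_j|/L\qquad\text{for }1\le j\le d.
\end{equation}
We may assume that $L\ge2$, so that $|A_j|\ge(2L+1)^j$. Given $y\in A_{j-1}$, an index $i$ and an integer $1\le v\le|y_i|$, decrease $|y_i|$ by $v$ and put $v$ in the new coordinate. By (G2) this gives a point of $A_j$, and each point arises at most $2j$ times. Hence $\sum_{y\in A_{j-1}}|y|_1\le2j|A_j|$, so at most $20|A_j|/L$ points $y$ have $|y|_1\ge Lj/10$. Since $\coth(1/L)\le L+1\le\frac23(2L+1)$, the number of the other points is at most
\[
e^{j/5}\sum_{y\in\ZZ^{j-1}}e^{-2|y|_1/L}=e^{j/5}\coth(1/L)^{j-1}\le2(2L+1)^{j-1}\le|A_j|/L.
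\]
This proves \eqref{eq:sections}, and in particular \eqref{eq:lines}.

Now let $\varphi(s)=|\{y\in\ZZ^{d-k}:(s,y)\in A\}|$ for $s=(s_1,s')\in\ZZ^k$. This function is even in each variable and decreases in each $|s_l|$. Suppose that $s_1\ge48L$. Every $y$ counted by $\varphi(s)$ has at least $d/4$ coordinates of modulus less than $16L$. Transfer $32L$ from $s_1$ to one of them by (G2). The resulting point has at most $d/8$ coordinates of modulus at least $32L$, so it arises at most $d/8$ times. Thus
\[
\varphi(s_1,s')\le\tfrac12\varphi(s_1-32L,s').
\]
Next, $\varphi(1,s')\le16\rho\varphi(0,s')$. This is trivial if $\rho\ge1/16$. Otherwise $L=1$ and every $y$ has at least $d/4$ zero coordinates. We move the first coordinate to one of them, and each outcome arises at most $4D$ times.

Together these bounds give $\varphi(s_1,s')\le C\rho e^{-c|s_1|/L}\varphi(0,s')$ for $s_1\ne0$. We repeat this in every variable and use $\varphi(0)\le(21/L)^k|A|$, which follows from \eqref{eq:sections}.
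\end{proof}

For $I\subseteq\ZZ$ let $n_I(x)$ be the number of coordinates of $x$ lying in $I$.

\begin{lemma}\label{lem:count}
There are absolute constants $C_2,c_2>0$ such that for every $\gamma\in(0,1)$ and every finite set $I\subset\ZZ$ the following holds.
\begin{enumerate}
\item[1.] If $w(I)\ge\gamma\rho$, then $K_A(\{n_I>C_2dw(I)\})\lesssim e^{-c\gamma D}$.
\item[2.] If $I\subseteq[-\lceil L/2\rceil,\lceil L/2\rceil]$ and $|I|\ge\gamma L$, then $K_A(\{n_I<c_2D|I|/L\})\lesssim e^{-c\gamma D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part let $k=\lfloor\gamma D/2\rfloor\le dw(I)$. By Lemma \ref{lem:marg} the $K_A$-mean of $\binom{n_I}k$ is at most $(C_0dw(I))^k/k!$. If $n_I>(2C_0+1)dw(I)$, then $\binom{n_I}k\ge(2C_0dw(I))^k/k!$. So this event has measure at most $2^{-k}$.

For the second part let $\ell=\lceil L/2\rceil$. The number of $x\in\mathcal X$ with exactly $m$ coordinates of modulus at least $\ell$ is at most
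\[
\binom dm2^m\binom{4LD}m(2\ell-1)^{d-m}\le L^d\Big(\frac{8e^2D^2}{\rho m^2}\Big)^m,
\]
where the last factor is $1$ for $m=0$. If $\beta$ is a small absolute constant and $m\le\beta D$, this is at most $L^d\rho^{-D}(3/2)^D$. By \eqref{eq:size},
\begin{equation}\label{eq:many}
K_A\big(\{x:|x_i|\ge\ell\text{ for at most $\beta D$ indices }i\}\big)\le(D+1)(3/4)^D.
\end{equation}
Let $J=\{s\in\ZZ:\ell\le|s|\le8L/\beta\}$. Since $|x|_1<4LD$, every $x\in A$ outside the set in \eqref{eq:many} has $n_J(x)\ge\beta D/2$.

Put $c_2=\beta^2/512$ and $k=\lfloor c_2\gamma D\rfloor$. Let $E$ consist of the $x\in A$ with $n_J(x)\ge\beta D/2$ and $n_I(x)<c_2D|I|/L$. For $x\in E$ we have $n_{J\setminus I}(x)\ge\beta D/4$, because $|I|\le3L$. Choose $k$ coordinates with values in $J\setminus I$ and replace them by arbitrary elements of $I$. There are at least $(\beta D|I|/8)^k/k!$ ways to do so, and the outcome lies in $A$ by (G1). It has at most $2c_2D|I|/L$ coordinates in $I$, so it arises at most $(2c_2D|I||J|/L)^k/k!$ times. Since $|J|\le16L/\beta$, we obtain $|E|\le2^{-k}|A|$.
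\end{proof}

\subsection{A comparison with product measures}

\begin{proof}[Proof of Proposition \ref{prop:part}]
Let $\eta=\eps/100$. Let $Q\ge8$ be large in terms of $\eta$, and put $\gamma=\eta^3(Q+2)^{-6}$. Set $b=1$ if $L<\eta^{-2}$, and $b=\lfloor\eta L\rfloor$ otherwise. Thus $\eta^2L\le b\le L$. Consider the cells
\[
I_l=\{s\in\ZZ:lb\le|s|<(l+1)b\},\qquad l\ge0.
\]
For $x\in\mathcal X$ write $n_l=n_{I_l}(x)$, so that $\sum_lln_l\le4D/\eta^2$. Let $\lambda_x$ be the probability measure equal to $n_l/(d|I_l|)$ at each point of $I_l$.

\emph{Step 1.} We show that
\begin{equation}\label{eq:types}
|A|^{-1}\lesssim_\eta e^{5\eta D}\lambda_x^{\otimes d}(x)\qquad\text{for }x\in A.
\end{equation}
Let $\mathcal T$ be the set of points with the same counts $(n_l)$ as $x$. Put $\varpi(m)=e^{-m}m^m/m!$ and $\varpi(0)=1$. This sequence decreases, and $\varpi(m)\ge(e\sqrt m)^{-1}$ for $m\ge1$. At most $3\sqrt D/\eta$ of the numbers $n_1,n_2,\ldots$ are non-zero. Hence
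\[
|\mathcal T|\lambda_x^{\otimes d}(x)=\lambda_x^{\otimes d}(\mathcal T)=\frac{\varpi(n_0)}{\varpi(d)}\prod_{l\ge1}\varpi(n_l)\ge(2e\sqrt D/\eta)^{-3\sqrt D/\eta}\gtrsim_\eta e^{-\eta D}.
\]
It remains to see that $|A|\ge e^{-4\eta D}|\mathcal T|$. If $b=1$, then $\mathcal T$ is the orbit of $x$ and lies in $A$. If $b>1$, then $D=d$. Form cells $I'_l$ of width $b'=\lfloor(1-\eta)b\rfloor$ in the same way. Suppose that $y$ has $n_l$ coordinates in $I_l'$ for every $l$. After a permutation,
\[
|y_i|\le(1-\eta)|x_i|+\eta L\qquad\text{for all }i,
\]
so $y\in A$ by convexity, (G1) and (G3). Since $|I_l'|\ge(1-3\eta)|I_l|$, there are at least $e^{-4\eta d}|\mathcal T|$ such points $y$. This proves \eqref{eq:types}.

\emph{Step 2.} Let $l_0=\lceil QL/b\rceil\le(Q+1)\eta^{-2}$. For $0\le l<l_0$ let $q_l$ be the least integer multiple of $\gamma\rho$ exceeding $n_l/d$. The sets $B$ are the level sets in $\mathcal X$ of the map $x\mapsto(q_l)_{l<l_0}$. We have $n_l\le4D$ for $l\ge1$ and $d-4D\le n_0\le d$, so their number is bounded in terms of $\eta$. Define
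\[
\tilde\mu(s)=\begin{cases}q_l/|I_l|&\text{if }s\in I_l,\ l<l_0,\\ w(s)&\text{if }|s|\ge l_0b,\end{cases}
\qquad\mu_B=\tilde\mu/\tilde\mu(\ZZ).
\]
At most $4D/Q$ coordinates of $x$ have modulus at least $l_0b$. Therefore, for $Q$ large,
\[
\tfrac12\le\tilde\mu(\ZZ)\le1+l_0\gamma\rho+C\rho Q^{-5}\le1+2\eta\rho.
\]
Property 2 follows from the construction, since $l_0\lesssim_\eta1$ and $\mu_B\lesssim_\eta1/L$.

If $|x_i|<l_0b$, then $\lambda_x(x_i)\le\tilde\mu(x_i)$. Otherwise $|x_i|\ge QL$ and $\lambda_x(x_i)\le\rho/b$, so that for $Q$ large
\[
\lambda_x(x_i)/\tilde\mu(x_i)\le\eta^{-2}W(x_i)^3\le e^{\eta|x_i|/L}.
\]
Multiplying over $i$ gives $\lambda_x^{\otimes d}(x)\le e^{6\eta D}\mu_B^{\otimes d}(x)$. With \eqref{eq:types} this yields property 1.

\emph{Step 3.} For $l<l_0$ we have $w(I_l)\ge\gamma\rho$ and $|I_l|\ge\gamma L$. Call $x$ typical if $n_l\le C_2dw(I_l)$ for all $l<l_0$, and $n_l\ge c_2D|I_l|/L$ for all cells contained in $[-\lceil L/2\rceil,\lceil L/2\rceil]$. By Lemma \ref{lem:count}, the other points have $K_A$-measure $O_\eta(e^{-c\gamma D})$.

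Suppose that $B$ contains a typical point. The values of $w$ on any one cell are comparable, and $q_l\le(C_2+1)w(I_l)$. Hence $\mu_B\lesssim w$. We also have $\mu_B(s)\gtrsim\rho/L$ for $|s|\le\lceil L/4\rceil$. Thus $\mu_B\ge c\rho\lambda$, where $\lambda$ is the uniform probability measure on these integers $s$. The usual bound for the Dirichlet kernel gives
\[
1-|\hat\mu_B(\theta)|\ge c\rho(1-|\hat\lambda(\theta)|)\gtrsim\psi_0(\theta).
\]
The constants in these estimates are absolute, and we take them as $C_1,c_1$ in \eqref{eq:reg}. Then $\mu_B$ is regular, and property 3 follows.
\end{proof}

\subsection{Analysis exploiting the Hoeffding decomposition}
Let $\mu$ be regular. For $1\le k\le d$ and $\nu_1,\ldots,\nu_k\in\ell^1(\ZZ)$, let $T(\nu_1,\ldots,\nu_k)$ be $1/k!$ times the sum, over distinct $i_1,\ldots,i_k\in\NN_d$, of the tensor products with $\nu_l$ in position $i_l$ and $\mu$ in the other $d-k$ positions. This is a symmetric multilinear expression, and $T(\nu,\ldots,\nu)$ is the coefficient of $z^k$ in $(\mu+z\nu)^{\otimes d}$. With $\pi_s=\frac12(\ind{\{s\}}+\ind{\{-s\}})$, set
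\[
T_s=T(\pi_{s_1}-\pi_0,\ldots,\pi_{s_k}-\pi_0)\qquad\text{for }s\in\ZZ_*^k.
\]

\begin{lemma}\label{lem:T}
For $r\in(1,2]$ and $s\in\ZZ_*^k$ we have
\[
\|T_s\|_{\ell^r\to\ell^r}\le\prod_{l=1}^k\frac{C_rW(s_l)}\rho,\qquad
|\hat T_s|\le\min\{\psi,e^{-c\psi}\}\prod_{l=1}^k\frac{CW(s_l)}\rho.
\]
\end{lemma}

\begin{proof}
Since $|\hat\mu|\le e^{-c_1\psi_0}$ and $\psi_0\le1$,
\begin{equation}\label{eq:sym}
\sum_{|S|=k}\prod_{i\in S}\psi_0(\xi_i)\prod_{i\notin S}|\hat\mu(\xi_i)|\le e^{c_1k}\frac{\psi^k}{k!}e^{-c_1\psi}\le C^k\min\{\psi,e^{-c\psi}\}.
\end{equation}
Together with \eqref{eq:w} this gives the second bound.

For the first, let $\mathcal V$ be the set of $\nu$ such that $\mu+\nu$ is a probability measure and $|\hat\nu|\le1-|\hat\mu|$. It is convex and contains $0$. For $\nu\in\mathcal V$, the operator $F(z)=(\mu+z\nu)^{\otimes d}$ is a contraction on $\ell^1$ when $z\in[0,1]$, and on $\ell^2$ when $|z|\le1$. Hence $F(\tanh^2\zeta)$ is a contraction on $\ell^1$ for real $\zeta$, and on $\ell^2$ for $|\operatorname{Im}\zeta|\le\pi/4$.

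By Stein's interpolation theorem, $F(\tanh^2\zeta)$ is a contraction on $\ell^q$, where $1/q=1-2|\operatorname{Im}\zeta|/\pi$. It is therefore a contraction on $\ell^r$ when $|\operatorname{Im}\zeta|\le\pi/(2r')$. The image of this strip under $\tanh^2$ contains a disc $|z|\le c_r$, so Cauchy's estimate gives
\[
\|T(\nu,\ldots,\nu)\|_{\ell^r\to\ell^r}\le c_r^{-k}.
\]
For $\nu_1,\ldots,\nu_k\in\mathcal V$ we use the polarization formula
\[
T(\nu_1,\ldots,\nu_k)=\frac1{k!}\sum_{S\subseteq\NN_k}(-1)^{k-|S|}T(\nu_S,\ldots,\nu_S),\qquad\nu_S=\sum_{l\in S}\nu_l\in k\mathcal V.
\]
It shows that $T(\nu_1,\ldots,\nu_k)$ has norm at most $(2e/c_r)^k$. By \eqref{eq:w} and \eqref{eq:reg}, $c\rho W(s)^{-1}(\pi_s-\mu)\in\mathcal V$ for all $s\in\ZZ$. It remains to write $\pi_s-\pi_0=(\pi_s-\mu)-(\pi_0-\mu)$ and use multilinearity.
\end{proof}

Let $\delta\in(0,1/2)$. Apply Proposition \ref{prop:part} with $\eps=\delta^2/2$, and assume that $D$ is so large that $M\le e^{\delta^2D/2}$ and $\delta D\ge1$. Fix a set $B$ for which $\mu=\mu_B$ is regular. Let $H=H_A$ denote either of the two families
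\[
K_A\ind B\qquad\text{or}\qquad\chi K_A\ind B.
\]
Let $X=(X_1,\ldots,X_d)$ have law $\mu^{\otimes d}$. The function $u=H/\mu^{\otimes d}$ is real and invariant, and satisfies $\EE|u(X)|\le1$ and $|u|\le e^{\delta^2D}$.

Let $\EE_i$ denote integration in the $i$-th variable against $\mu$. The operators
\[
\Pi_k=\sum_{|S|=k}\prod_{i\in S}(1-\EE_i)\prod_{i\notin S}\EE_i,\qquad0\le k\le d,
\]
are orthogonal projections on $L^2(\mu^{\otimes d})$. They sum to the identity and commute with permutations and sign changes. Put
\[
H_k=(\Pi_ku)\mu^{\otimes d},\qquad H^{\lo}=\sum_{0\le k\le\delta D}H_k,\qquad H^{\hi}=H-H^{\lo}.
\]
Then $H_0=\hat H(0)\mu^{\otimes d}$, and $H_k(x)=\sum_{|S|=k}h_k(x_S)\prod_{i\notin S}\mu(x_i)$, where $x_S=(x_i)_{i\in S}$ and
\begin{equation}\label{eq:hk}
h_k(s)=\sum_{E\subseteq\NN_k}(-1)^{k-|E|}H^{(|E|)}(s_E)\prod_{l\in\NN_k\setminus E}\mu(s_l).
\end{equation}
The function $h_k$ is symmetric. In each variable it is even and has sum zero. Therefore
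\begin{equation}\label{eq:rep}
\hat h_k(\theta)=\sum_{s\in\ZZ_*^k}h_k(s)\prod_{l=1}^k(\cos(2\pi s_l\theta_l)-1),\qquad H_k=\sum_{s\in\ZZ_*^k}h_k(s)T_s.
\end{equation}
The dependence on $A$ is now confined to the coefficients $h_k(s)$. We estimate them by the symmetrization method for $U$-statistics, see \cite{dG}.

\begin{lemma}\label{lem:h}
For $1\le k\le\delta D$ we have $|h_k|\le(Cw)^{\otimes k}$ and
\[
\sum_{s\in\ZZ_*^k}|h_k(s)|\le(C\rho\sqrt\delta)^k.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:hk}, \eqref{eq:reg} and Lemma \ref{lem:marg}. For the second, let $\phi=\operatorname{sgn}h_k$ on $\ZZ_*^k$ and $\phi=0$ elsewhere. Let $X'$ be an independent copy of $X$. For $|S|=k$ put
\[
\Delta_S=\sum_{E\subseteq S}(-1)^{k-|E|}\phi(X_E,X'_{S\setminus E}),\qquad U=\sum_{|S|=k}\Delta_S.
\]
The conditional expectation of $\Delta_S$ given $X$ is $\prod_{i\in S}(1-\EE_i)\phi(X_S)$. Since $u$ is invariant,
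\begin{equation}\label{eq:U}
\sum_{s\in\ZZ_*^k}|h_k(s)|=\EE[u(X)\Delta_{\NN_k}]=\binom dk^{-1}\EE[u(X)U].
\end{equation}

Exchanging $X_i$ and $X_i'$ changes the sign of $\Delta_S$ if $i\in S$, and has no effect on it otherwise. So $U$ has the same law as $\sum_S\Delta_S\prod_{i\in S}\epsilon_i$, with independent random signs $\epsilon_i$. Bonami's inequality \cite{Bon} states that
\[
\Big\|\sum_{|S|=k}c_S\prod_{i\in S}\epsilon_i\Big\|_{L^q}\le(q-1)^{k/2}\Big(\sum_{|S|=k}c_S^2\Big)^{1/2}\qquad\text{for }q\ge2.
\]
We use it with $q=2\delta D/k$.

Let $J$ be the number of indices with $(X_i,X_i')\ne(0,0)$. We have $|\Delta_S|\le2^k$, and $\Delta_S=0$ unless $S$ consists of such indices. Hence $\sum_S\Delta_S^2\le4^k(eJ/k)^k$. The variable $J$ is binomial with mean $O(D)$, so $\EE J^D\le D!\,\EE e^J\le(CD)^D$. As $qk/2\le D$, we obtain
\[
\|U\|_{L^q}\le(CqD/k)^{k/2}\le(C\sqrt\delta D/k)^k.
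\]
Also $\|u(X)\|_{L^{q'}}\le e^{\delta^2D/q}\le e^k$. The lemma follows from \eqref{eq:U}, H\"older's inequality and $\binom dk\ge(d/k)^k$.
\end{proof}

\begin{lemma}\label{lem:low}
For $r\in(1,2]$ and $1\le k\le\delta D$ we have
\[
\big\|\max_A|H_k*f|\big\|_r\le\big(C_r\delta^{1/(2r')}\big)^k\|f\|_r,\qquad H_k\prec(C\delta^{1/4})^k\min\{\psi,e^{-c\psi}\},
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
By \eqref{eq:rep}, Lemma \ref{lem:h} and H\"older's inequality,
\[
|H_k*f|^r\le(C\rho\sqrt\delta)^{k(r-1)}\sum_{s\in\ZZ_*^k}(Cw)^{\otimes k}(s)|T_s*f|^r.
\]
The right-hand side does not depend on $A$. We sum over $\ZZ^d$ and apply Lemma \ref{lem:T} and \eqref{eq:w}. The powers of $\rho$ cancel, which gives the first bound. The second follows in the same way from \eqref{eq:CS} and the bound for $\hat T_s$.
\end{proof}

\begin{lemma}\label{lem:high}
If $\delta$ is smaller than an absolute constant, then $H^{\hi}\prec e^{-c\delta D}$ on $\Omega$.
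\end{lemma}

\begin{proof}
Let $\Pi=\sum_{k>\delta D}\Pi_k$ and $e_\xi(x)=e(x\cdot\xi)$. Let $E_\xi$ be the orthogonal projection of $e_\xi$ onto the invariant functions, that is, its average over permutations and sign changes. Norms in this proof are those of $L^2(\mu^{\otimes d})$. Since $u$ is invariant, $\widehat{H^{\hi}}(\xi)=\sum_xH(x)\Pi E_\xi(x)$. Thus \eqref{eq:CS} gives
\begin{equation}\label{eq:hi}
H^{\hi}\prec e^{\delta^2D/2}\|\Pi E_\xi\|.
\end{equation}

We estimate this norm in two ways. First,
\[
\sum_{k=0}^de^k\|\Pi_ke_\xi\|^2=\prod_{i=1}^d\big(1+(e-1)(1-\hat\mu(\xi_i)^2)\big)\le e^{C\psi(\xi)},
\]
so $\|\Pi E_\xi\|^2\le\|\Pi e_\xi\|^2\le e^{C\psi(\xi)-\delta D}$. Second, averaging over the permutations $\tau$ of $\NN_d$,
\[
\|E_\xi\|^2=\langle E_\xi,e_\xi\rangle=\frac1{d!}\sum_\tau\prod_{i=1}^d\frac{\hat\mu(\xi_i+\xi_{\tau(i)})+\hat\mu(\xi_i-\xi_{\tau(i)})}2.
\]
Let $S_\xi=\{j:\|\xi_j\|\le1/4\}$. If $\tau(i)\in S_\xi$, then $\|\xi_i\pm\xi_{\tau(i)}\|\ge\|\xi_i\|/2$ for at least one sign. The $i$-th factor then has modulus at most $a_i=1-c_1\psi_0(\xi_i)/8$. The other factors have modulus at most $1$.

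The set $\tau^{-1}(S_\xi)$ is uniformly distributed among the sets of size $m=|S_\xi|$, and $m\ge d/2$ for $\xi\in\Omega$. By Maclaurin's inequality \cite[Theorem 52]{HLP},
\[
\|E_\xi\|^2\le\binom dm^{-1}\sum_{|S|=m}\prod_{i\in S}a_i\le\Big(\frac1d\sum_{i=1}^da_i\Big)^m\le e^{-c_1\psi(\xi)/16}.
\]
The smaller of the two bounds is at most $e^{-c\delta D}$. Inserting this into \eqref{eq:hi} proves the lemma.
\end{proof}

\subsection{All together}

\begin{proof}[Proof of Proposition \ref{prop:dec}]
Choose $\delta=\delta(r)$ so small that Lemma \ref{lem:high} applies and that the geometric factors in Lemma \ref{lem:low}, for the exponents $r$ and $2$, are at most $2^{-k}$. Then take $D_0$ large. Summing over $k$, we see that $\max_A|H^{\lo}*f|$ is bounded on $\ell^r$ and $\ell^2$, and that
\begin{equation}\label{eq:lo}
H^{\lo}\prec e^{-c\psi},\qquad H^{\lo}-\hat H(0)\Id\prec\psi.
\end{equation}
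For $k=0$ we used here $|\widehat{\mu^{\otimes d}}|\le e^{-c_1\psi}$ and $|\widehat{\mu^{\otimes d}}-1|\lesssim\psi$.

From now on $\sum_B$ runs over the sets $B$ with $\mu_B$ regular. Define
\begin{equation}\label{eq:Gamma}
\Gamma_A=\sum_B\Big((K_A\ind B)^{\lo}+\chi\cdot(\chi K_A\ind B)^{\lo}\Big),\qquad R_A=K_A-\Gamma_A.
\end{equation}
The bounds for $\Gamma_A$ follow, since there are at most $M$ terms.

Let $\Phi_A$ be $K_A$ or $\chi K_A$. The part of $\Phi_A$ carried by the remaining sets $B$ is dominated by $K^\sharp$ and has total variation at most $Me^{-aD}$. By \eqref{eq:CS}, and by \eqref{eq:env} with $\eps=a/2$, this part is $\prec e^{-aD/4}$. Combining this with Lemma \ref{lem:high} and decreasing $a$, we get
\begin{equation}\label{eq:approx}
\Phi_A-\sum_B(\Phi_A\ind B)^{\lo}\prec e^{-aD}\quad\text{on }\Omega.
\end{equation}
For $\xi\in\Omega$ we have $\psi(\xi^*)\ge D/32$, so \eqref{eq:lo} gives $\chi H^{\lo}\prec e^{-cD}$ on $\Omega$. With \eqref{eq:approx}, and decreasing $a$ again, this shows that both $R_A$ and $\chi R_A$ are $\prec e^{-aD}$ on $\Omega$. Since $\Omega\cup\Omega^*=\TT^d$, we conclude that $R_A\prec e^{-aD}$.
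\end{proof}

\section{Estimates for the maximal function: all scales}\label{sec:3}

Let $\sigma$ be the uniform probability measure on the $2d$ nearest neighbours of the origin. Let $P_t$ be the convolution semigroup with multiplier $e^{-t\vartheta}$, where
\[
\vartheta(\xi)=d\big(1-\hat\sigma(\xi)^2\big)=\frac4d\sum_{i=1}^d\sin^2(\pi\xi_i)\sum_{i=1}^d\cos^2(\pi\xi_i).
\]
Then $\vartheta(\xi^*)=\vartheta(\xi)$, and $\vartheta(\xi)\simeq|\xi|^2$ on $\Omega$. The kernel of $P_t$ is an even probability measure, so $(P_t)$ is a symmetric diffusion semigroup. By Stein's theorems \cite[Chapters III and IV]{St1}, for $1<q<\infty$,
\begin{equation}\label{eq:Stein}
\big\|\sup_{t>0}|P_tf|\big\|_q+\Big\|\Big(\int_0^\infty t|\partial_tP_tf|^2\,{\rm d}t\Big)^{1/2}\Big\|_q\lesssim_q\|f\|_q.
\end{equation}

For $N\in\DD$ put $t_N=\rho L^2\ge1/d$. This sequence increases, and $t_{2N}\ge2t_N$ for all $N$ with at most one exception. For $A\in\cA_N$ define
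\[
Z_A=P_{t_N}(\alpha_A\Id+\beta_A\sigma),\qquad\alpha_A=K_A(\{\chi=1\}),\quad\beta_A=K_A(\{\chi=-1\}).
\]
The multipliers of $Z_A$ and $K_A$ agree at $0$ and at $(1/2,\ldots,1/2)$.

\begin{proposition}\label{prop:l2}
There is an absolute constant $\kappa\in(0,1)$ such that for every $N\in\DD$,
\[
K_A-Z_A\prec\min\{t_N\vartheta,(t_N\vartheta)^{-1}\}^\kappa,
\]
with an absolute implied constant.
\end{proposition}

Granting this proposition for now, we prove the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By interpolation with $p=\infty$ we may assume that $p\in(1,2)$. Every set $G\cap\ZZ^d\ne\{0\}$ belongs to some $\cA_N$. Fix $N_0$, and let $\mathfrak B\in[1,\infty)$ be the norm on $\ell^p$ of $f\mapsto\max_{N\le N_0}\max_{A\in\cA_N}|K_A*f|$. It suffices to show that $\mathfrak B\lesssim_p1$.

For $N\le N_0$ choose arbitrary sets $A_N(x)\in\cA_N$, $x\in\ZZ^d$, and put
\[
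U_Ng(x)=(K_{A_N(x)}-Z_{A_N(x)})*g(x).
\]
Let $r=(1+p)/2$. By Theorem \ref{thm:single} and \eqref{eq:Stein}, the map $(g_N)\mapsto(U_Ng_N)$ has norm $O_p(1)$ on $\ell^r(\ZZ^d;\ell^r)$. Since $K_A$ and $Z_A$ are non-negative, it has norm $O_p(\mathfrak B)$ on $\ell^p(\ZZ^d;\ell^\infty)$. By interpolation in mixed norm spaces \cite{BP}, its norm on $\ell^q(\ZZ^d;\ell^2)$ is $O_p(\mathfrak B^{1-r/2})$, where
\[
\frac1q=\frac12+\frac{1-r/2}p,\qquad\text{so that}\qquad1<q<p.
\]

Let $S_{N,l}=P_{2^lt_N}-P_{2^{l+1}t_N}$ for $l\in\ZZ$. Then $f=\sum_lS_{N,l}f$ in $\ell^2$, and
\[
|S_{N,l}f|^2\le\int_{2^lt_N}^{2^{l+1}t_N}t|\partial_tP_tf|^2\,{\rm d}t.
\]
For fixed $l$ these intervals have bounded overlap. Hence \eqref{eq:Stein} gives
\[
\Big\|\Big(\sum_{N\le N_0}|U_NS_{N,l}f|^2\Big)^{1/2}\Big\|_q\lesssim_p\mathfrak B^{1-r/2}\|f\|_q.
\]
The multiplier of $S_{N,l}$ is $O(\min\{2^lt_N\vartheta,(2^lt_N\vartheta)^{-1}\})$. So by Proposition \ref{prop:l2},
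\[
\sum_{N\le N_0}\|U_NS_{N,l}f\|_2^2\lesssim2^{-\kappa|l|}\int_{\TT^d}\sum_{N\in\DD}\min\{t_N\vartheta,(t_N\vartheta)^{-1}\}^\kappa|\hat f|^2\,{\rm d}\xi\lesssim2^{-\kappa|l|}\|f\|_2^2.
\]
We interpolate the last two estimates and sum over $l$. This yields $\|\max_N|U_Nf|\|_p\lesssim_p\mathfrak B^{1-r/2}\|f\|_p$.

The sets $A_N(x)$ were arbitrary, and $|Z_A*f|\le\sup_tP_t(|f|+\sigma*|f|)$. Therefore $\mathfrak B\lesssim_p1+\mathfrak B^{1-r/2}$, and so $\mathfrak B\lesssim_p1$.
\end{proof}

\subsection{Estimates at high frequencies}
We fix $N$ again and use the construction of Section \ref{sec:2} with $r=3/2$. Thus $\delta$, $a$, $M$ and $D_0$ are absolute constants. The letter $\kappa$ denotes a positive absolute constant which may decrease from line to line. We will use twice the elementary inequality
\begin{equation}\label{eq:elem}
\min\{e^{-aD},e^Dy^{1/2}\}\le y^\kappa\qquad\text{for }0<y\le1,
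\end{equation}
which is checked separately for $y^{1/4}\le e^{-D}$ and $y^{1/4}>e^{-D}$.

The function $\psi$ does not grow when a single frequency becomes very large. The next lemma supplies the missing decay.

\begin{lemma}\label{lem:decay}
We have $K_A\prec\max\{1,L|\xi|_\infty\}^{-\kappa}$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:single}, $K_A\prec1$. So we may assume that $L\ge2$, and then $\rho=1$ and $D=d$. For $v\in\DD$ with $v\le L$, let $\Theta_v=\{\xi:1/4<v|\xi|_\infty\le1/2\}$. These sets are disjoint and cover $\{L|\xi|_\infty\ge1\}$. It suffices to prove, uniformly in $v$, that
\begin{equation}\label{eq:shell}
K_A\prec(v/L)^\kappa\quad\text{on }\Theta_v.
\end{equation}
Indeed, summing over $v$ by the Cauchy--Schwarz inequality then gives the lemma with $\kappa/2$.

For $\xi\in\Theta_v$ let $j=j(\xi)$ be the first index with $\|\xi_j\|=|\xi|_\infty$. Then $1-\cos(2\pi v\xi_j)\ge1$. For a function $g$ of several integer variables, let $\nabla_ig$ be $g$ minus the average of its translates by $v$ and $-v$ in the $i$-th variable. On the Fourier side $\nabla_i$ is multiplication by $1-\cos(2\pi v\xi_i)$.

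\emph{A crude bound.} By \eqref{eq:lines}, at most $21|A|/L$ lines in a given coordinate direction meet $A$, and each meets it in an interval. Hence $\|\nabla_iK_A\|_1\lesssim v/L$. Also $|\nabla_iK_A|$ is dominated by the sum of three translates of $K^\sharp$. We split $\Theta_v$ into $d$ parts according to $j(\xi)$, and write $\hat K_A=\widehat{\nabla_jK_A}/(1-\cos(2\pi v\xi_j))$. Then \eqref{eq:CS} and \eqref{eq:env} give
\begin{equation}\label{eq:crude}
K_A\prec d\big(\|K^\sharp\|_1v/L\big)^{1/2}\lesssim e^D(v/L)^{1/2}\quad\text{on }\Theta_v.
\end{equation}
This proves \eqref{eq:shell} if $D<D_0$. Assume that $D\ge D_0$. We treat the two kinds of terms in \eqref{eq:Gamma} separately.

\emph{The case $H=\chi K_A\ind B$.} By property 2 of Proposition \ref{prop:part}, the sum of $H$ along a line in the last coordinate direction has modulus at most $M/|A|$. So $H^{(k)}$ has total variation $O(1/L)$ for $0\le k<d$. By \eqref{eq:hk}, $\sum_s|h_k(s)|\lesssim2^k/L$. Using this in place of the second bound of Lemma \ref{lem:h} in the proof of Lemma \ref{lem:low}, we get $H_k\prec C^kL^{-1/2}$ on all of $\TT^d$ for $0\le k\le\delta D$. The same bound then holds for $\chi H_k$.

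\emph{The case $H=K_A\ind B$.} Property 2 and \eqref{eq:lines} give $\|\nabla_1H\|_1\lesssim v/L$ and $\sum_s|\nabla_1\mu(s)|\lesssim v/L$. For $1\le k\le\delta D$ it follows from \eqref{eq:hk} and Lemma \ref{lem:h} that
\[
\sum_s|\nabla_1h_k(s)|\lesssim2^kv/L,\qquad|\nabla_1h_k|\le(Cw)^{\otimes k}.
\]
The second bound uses $v\le L$ and $\rho=1$. The function $\nabla_1h_k$ is even and has sum zero in each variable, so the first formula in \eqref{eq:rep} applies to it too. For $\xi\in\Theta_v$ we have
\begin{align*}
\hat H_k(\xi)={}&\hat\mu(\xi_j)\sum_{|S|=k,\ j\notin S}\hat h_k(\xi_S)\prod_{i\notin S\cup\{j\}}\hat\mu(\xi_i)\\
&+\frac1{1-\cos(2\pi v\xi_j)}\sum_{|S|=k,\ j\in S}\widehat{\nabla_1h_k}(\xi_j,\xi_{S\setminus\{j\}})\prod_{i\notin S}\hat\mu(\xi_i),
\end{align*}
and $|\hat\mu(\xi_j)|\le\sum_s|\nabla_1\mu(s)|\lesssim v/L$. Expand both Fourier transforms by \eqref{eq:rep}, and use \eqref{eq:w} and \eqref{eq:sym}, in $d-1$ variables for the first line. The first line takes the form $\sum_sh_k(s)\beta(s,\xi)$ with $|\beta(s,\xi)|\le(v/L)\prod_lCW(s_l)$. The second takes the form $\sum_s\nabla_1h_k(s)\beta(s,\xi)$ with $|\beta(s,\xi)|\le\prod_lCW(s_l)$. By \eqref{eq:CS}, $H_k\prec C^k(v/L)^{1/2}$ on $\Theta_v$. For $k=0$ this follows directly from the bound on $\hat\mu(\xi_j)$.

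In both cases we also have $H_k\prec2^{-k}$. A geometric mean of the two bounds gives $2^{-k/2}(v/L)^\kappa$, which is summable in $k$. Thus $\Gamma_A\prec(v/L)^\kappa$ on $\Theta_v$, and Proposition \ref{prop:dec} gives
\[
K_A\prec(v/L)^\kappa+e^{-aD}\quad\text{on }\Theta_v.
\]
Together with \eqref{eq:crude} and \eqref{eq:elem} this proves \eqref{eq:shell}.
\end{proof}

\subsection{All together}

\begin{proof}[Proof of Proposition \ref{prop:l2}]
Let $(\Phi_A,Y_A)$ be either $(K_A,Z_A)$ or $(\chi K_A,\chi Z_A)$, and put $y=t_N|\xi|^2$. It suffices to show that $\Phi_A-Y_A\prec\min\{y,y^{-1}\}^\kappa$ on $\Omega$. All bounds below are on $\Omega$.

We have $\hat Y_A=e^{-t_N\vartheta}(\alpha_A\pm\beta_A\hat\sigma)$ and $\hat\Phi_A(0)=\alpha_A\pm\beta_A$. Moreover $1-\hat\sigma\lesssim|\xi|^2/d\le y$. Since $Y_A$ is a combination of two fixed kernels with bounded coefficients,
\begin{equation}\label{eq:Y}
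Y_A-\hat\Phi_A(0)\Id\prec y,\qquad Y_A\prec e^{-cy}.
\end{equation}
By \eqref{eq:lo}, \eqref{eq:approx}, property 3 of Proposition \ref{prop:part} and $\psi\le\min\{y,D\}$,
\begin{equation}\label{eq:Phi}
\Phi_A-\hat\Phi_A(0)\Id\prec y+e^{-aD},\qquad\Phi_A\prec e^{-c\psi}.
\end{equation}
For $D<D_0$ these two bounds follow directly from \eqref{eq:env}.

Consider first the region $y\le1$. Since $K^\sharp$ is invariant and supported in $\mathcal X$,
\[
\sum_xK^\sharp(x)|e(x\cdot\xi)-1|^2\lesssim\frac{|\xi|^2}d\sum_xK^\sharp(x)|x|^2\lesssim\|K^\sharp\|_1Dy.
\]
Hence $\Phi_A-\hat\Phi_A(0)\Id\prec e^Dy^{1/2}$ by \eqref{eq:CS} and \eqref{eq:env}. Combining this with \eqref{eq:Phi}, \eqref{eq:elem} and \eqref{eq:Y}, we get $\Phi_A-Y_A\prec y^\kappa$ in this region.

Now consider the region $y>1$. For $\xi\in\Omega$ we have $|\xi^*|_\infty\ge1/4\ge|\xi|_\infty/2$. So Lemma \ref{lem:decay} gives $\Phi_A\prec\max\{1,L|\xi|_\infty\}^{-\kappa}$ for both choices of $\Phi_A$. Since
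\[
y\le\psi(\xi)\max\{1,L|\xi|_\infty\}^2,
\]
either $\psi(\xi)\ge y^{1/2}$ or $L|\xi|_\infty\ge y^{1/4}$. With \eqref{eq:Phi} this gives $\Phi_A\prec y^{-\kappa/4}$, and \eqref{eq:Y} completes the proof.
\end{proof}

\section{Continuous averages, spheres and a counterexample}\label{sec:4}

\begin{proof}[Proof of Corollary \ref{cor:cont}]
Let $p<\infty$, let $f$ be continuous with compact support, and fix finitely many bodies $G\in\cF_d$. For $h>0$ let $M_h^Gf(x)$ be the average of $f(x-hy)$ over $y\in h^{-1}G\cap\ZZ^d$. Apply Theorem \ref{thm:main} to $z\mapsto f(x_0+hz)$, and integrate the $p$-th powers over $x_0\in[0,h)^d$. This gives $\|\max_G|M^G_hf|\|_{L^p}\le C_p\|f\|_{L^p}$. As $h\to0$ we have $M_h^Gf\to M^Gf$ pointwise, so Fatou's lemma gives the same bound for $\max_G|M^Gf|$. By density it holds for all $f\in L^p$.

Finally, $G\mapsto M^Gf(x)$ is continuous in the Hausdorff metric. Hence the supremum may be restricted to a countable subfamily of $\cF_d$, and we conclude by monotone convergence.
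\end{proof}

The next proof uses Theorem \ref{thm:main} only for Euclidean balls, the case established in \cite{JS,HNW}.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Let $k=k(p)$ be the least integer with $k\ge5$ and $p>k/(k-2)$, so that $d\ge k$. By \cite{MSW}, the operator $\sup_n|\mathcal S^k_nf|$ is bounded on $\ell^p(\ZZ^k)$. We may thus assume that $d>k$. Write $x=(x',x'')\in\ZZ^k\times\ZZ^{d-k}$, and let $g$ be this maximal function of $f$ taken in the variable $x'$. Then $\|g\|_p\lesssim_p\|f\|_p$.

Let $r_k(m)$ be the number of representations of $m$ as a sum of $k$ squares. Slicing the sphere, we obtain
\[
|\mathcal S_n^df(x)|\le\sum_{z\in\ZZ^{d-k}}\lambda_n(z)g(x',x''-z),\qquad\lambda_n(z)=\frac{r_k(n-|z|^2)}{r_d(n)},
\]
and $\lambda_n$ is a probability measure. For $k\ge5$ one has the classical estimate $r_k(m)\simeq_k(m+1)^{k/2-1}$ for all $m\ge0$, see \cite{Gro}. Therefore $\lambda_n\simeq_k\tilde\lambda_n$, where
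\[
\tilde\lambda_n(z)=r_d(n)^{-1}(n+1-|z|^2)^{k/2-1}\ind{\{|z|^2\le n\}}.
\]
This is a non-increasing function of $|z|$ with total mass $O_k(1)$. So it is a combination of normalized indicators of discrete Euclidean balls, with non-negative coefficients of sum $O_k(1)$. Consequently $\sup_n|\mathcal S_n^df|$ is at most $O_k(1)$ times the maximal function of $g$ over Euclidean balls in the variable $x''$. Theorem \ref{thm:main} in $\ZZ^{d-k}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
Let $m=\lfloor d/6\rfloor$ and $\Delta=\{x\in[0,1]^d:\sum_ix_i\le m\}$. Let $G$ be the convex hull of $\Delta\cup(-\Delta)$. Fix an integer $n\in[m,2m)$ and put $t=n/m<2$.

A point of $tG$ has the form $t\theta y-t(1-\theta)z$ with $y,z\in\Delta$ and $\theta\in[0,1]$. If one of its coordinates is at least $1$, then $t(1-\theta)<1$, so all its coordinates exceed $-1$. It follows that
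\[
tG\cap\ZZ^d=E_n\cup(-E_n),\qquad E_n=\Big\{x\in\{0,1\}^d:\sum_ix_i\le n\Big\}.
\]
Since $n\le d/3$, we have $|E_n|\le2\binom dn$. So at least a quarter of the points of $tG\cap\ZZ^d$ satisfy $\sum_ix_i=n$.

For $R\in\NN$ let $f$ be the indicator of the set of $x\in\ZZ^d$ with $\sum_ix_i=0$ and $|x_i|\le R+1$ for $i<d$. Then $\cM^{tG}f(x)\ge1/4$ whenever $\sum_ix_i=n$ and $|x_i|\le R$ for $i<d$. There are $m$ admissible values of $n$, and hence
\[
\mathcal C_p(d,G)^p\ge4^{-p}m\Big(\frac{2R+1}{2R+3}\Big)^{d-1}.
\]
Letting $R\to\infty$ proves the proposition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ald} J. M. Aldaz, \emph{The weak type $(1,1)$ bounds for the maximal function associated to cubes grow to infinity with the dimension}, Ann. of Math. 173 (2011).

\bibitem{BP} A. Benedek, R. Panzone, \emph{The spaces $L^p$, with mixed norm}, Duke Math. J. 28 (1961).

\bibitem{Bon} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier 20 (1970).

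\bibitem{B1} J. Bourgain, \emph{On high dimensional maximal functions associated to convex bodies}, Amer. J. Math. 108 (1986).

\bibitem{B2} J. Bourgain, \emph{On the $L^p$-bounds for maximal functions associated to convex bodies in $\RR^n$}, Israel J. Math. 54 (1986).

\bibitem{B3} J. Bourgain, \emph{On the Hardy--Littlewood maximal function for the cube}, Israel J. Math. 203 (2014).

\bibitem{BMSW1} J. Bourgain, M. Mirek, E. M. Stein, B. Wr\'obel, \emph{Dimension-free estimates for discrete Hardy--Littlewood averaging operators over the cubes in $\ZZ^d$}, Amer. J. Math. 141 (2019).

\bibitem{BMSW2} J. Bourgain, M. Mirek, E. M. Stein, B. Wr\'obel, \emph{On discrete Hardy--Littlewood maximal functions over the balls in $\ZZ^d$: dimension-free estimates}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2256, Springer, 2020.

\bibitem{Car} A. Carbery, \emph{An almost-orthogonality principle with applications to maximal functions associated to convex bodies}, Bull. Amer. Math. Soc. 14 (1986).

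\bibitem{CK} I. Csisz\'ar, J. K\"orner, \emph{Information Theory: Coding Theorems for Discrete Memoryless Systems}, 2nd ed., Cambridge Univ. Press, 2011.

\bibitem{dG} V. de la Pe\~na, E. Gin\'e, \emph{Decoupling: From Dependence to Independence}, Springer, 1999.

\bibitem{Gro} E. Grosswald, \emph{Representations of Integers as Sums of Squares}, Springer, 1985.

\bibitem{HLP} G. H. Hardy, J. E. Littlewood, G. P\'olya, \emph{Inequalities}, 2nd ed., Cambridge Univ. Press, 1952.

\bibitem{Hoe} W. Hoeffding, \emph{A class of statistics with asymptotically normal distribution}, Ann. Math. Statist. 19 (1948).

\bibitem{HNW} M. Hormozi, J. Niksi\'nski, B. Wr\'obel, \emph{Dimension-free estimates for full discrete maximal functions associated with Euclidean balls and spheres}, arXiv:2609.10763.

\bibitem{JS} K. Jin, Q. Su, \emph{Full-radius dimension-free maximal inequalities for discrete Euclidean balls}, arXiv:2609.08433.

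\bibitem{KMPW} D. Kosz, M. Mirek, P. Plewa, B. Wr\'obel, \emph{Some remarks on dimension-free estimates for the discrete Hardy--Littlewood maximal functions}, Israel J. Math. 254 (2023).

\bibitem{KNW} D. Kosz, J. Niksi\'nski, B. Wr\'obel, \emph{Uniform estimates for Delannoy numbers and dimension-free estimates for discrete maximal functions over cross-polytopes}, arXiv:2604.15844.

\bibitem{MSW} A. Magyar, E. M. Stein, S. Wainger, \emph{Discrete analogues in harmonic analysis: spherical averages}, Ann. of Math. 155 (2002).

\bibitem{MSzW} M. Mirek, T. Z. Szarek, B. Wr\'obel, \emph{Dimension-free estimates for discrete maximal functions over cubes in $\ZZ^d$}, arXiv:2609.24030.

\bibitem{Mul} D. M\"uller, \emph{A geometric bound for maximal functions associated to convex bodies}, Pacific J. Math. 142 (1990).

\bibitem{NSW} A. Nagel, E. M. Stein, S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. 75 (1978).

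\bibitem{Nik} J. Niksi\'nski, \emph{High-dimensional discrete 1-symmetric convex bodies and dimension-free estimates for maximal functions}, arXiv:2608.17302.

\bibitem{NW} J. Niksi\'nski, B. Wr\'obel, \emph{Dimension-free estimates for discrete maximal functions and lattice points in high-dimensional spheres and balls with small radii}, arXiv:2503.16952.

\bibitem{St1} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Ann. of Math. Studies 63, Princeton Univ. Press, 1970.

\bibitem{St2} E. M. Stein, \emph{The development of square functions in the work of A. Zygmund}, Bull. Amer. Math. Soc. 7 (1982).

\end{thebibliography}

\end{document}
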